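\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\CAlg}{\operatorname{CAlg}}
\newcommand{\aut}{\operatorname{aut}}
\newcommand{\ult}{{\textstyle\prod_{\cU}}}

\begin{document}
\title{Free rank of symmetry at large primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a simply connected finite CW complex. We prove that, for all but finitely many primes $p$, the largest rank of an elementary abelian $p$-group acting freely on a finite dimensional complex homotopy equivalent to $X$ is the toral rank of $X$ over $\Q_p$. This determines the stable free rank of symmetry of $X$, which Hanke computed for products of spheres. We also prove that Halperin's toral rank conjecture is equivalent to Carlsson's conjecture at large primes.
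\end{abstract}

\section{Introduction}

Let $X$ be a nonempty space, and write $b(X;k)=\dim_k H^*(X;k)$ for a field $k$. We denote by $\rk_p(X)$ the supremum of the integers $r$ such that $X$ is homotopy equivalent to a finite dimensional free $(\Z/p)^r$-CW complex. The number $\limsup_p\rk_p(X)$ is the stable free rank of symmetry of the homotopy type of $X$.

Let $K$ be a field of characteristic zero. A \emph{toral pair} of rank $r$ over $K$ is a pair $(A,t)$ such that
$$\left\{\begin{array}{ll}
(i)& A \mbox{ is a finite dimensional commutative cochain algebra over } K,\\
& \mbox{with } A^0=K \mbox{ and } A^1=0,\\
(ii)& t=(t_1,\ldots,t_r) \mbox{ is a family of linearly independent cocycles in } A^2.
\end{array}\right.$$
We put $A_t=(A\otimes\land(x_1,\ldots,x_r),\ dx_i=t_i)$. Suppose that $X$ is a simply connected finite complex with minimal model $(\land V,d)$. We call $(A,t)$ a toral pair \emph{for $X$} if there is a quasi-isomorphism $\land V\otimes K\to A_t$. The largest rank of such a pair is the \emph{toral rank of $X$ over $K$}, denoted $\rk_K(X)$. By a theorem of Halperin \cite{Hal}, $\rk_\Q(X)$ is the largest dimension of a torus acting almost freely on a finite complex of the rational homotopy type of $X$.

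Our purpose is to compare the free actions of $(\Z/p)^r$, for large $p$, with those of the torus $T^r$. Each of the two theories has a central conjecture. Halperin \cite{Hal} conjectured that $b(X;\Q)\geq 2^r$ if $T^r$ acts almost freely on a finite complex $X$. Carlsson's conjecture \cite{Ca} asserts that $b(X;\F_p)\geq 2^r$ if $(\Z/p)^r$ acts freely on $X$. VandeBogert \cite{Va} has recently proved the latter for $p=2$. For odd $p$, and over $\Q$, the conjectures are open, and Iyengar and Walker \cite{IW} have shown that their analogues for complexes without a multiplication are false.

An almost free torus action restricts to a free action of $(\Z/p)^r$ for every large $p$. Much less is known in the other direction. Hanke \cite{Han} proved that the free $p$-rank of a product of spheres $X$ is the number of its odd dimensional factors when $p>3\dim X$. He points out that this cannot be obtained from the case of tori by passing to a limit of the actions, because Browder has constructed free actions at arbitrarily large primes which do not extend to a torus. Mundet i Riera \cite{Mu} considers the stable free rank of an arbitrary closed manifold. Daura Serrano \cite{DS} compares Halperin's conjecture with the \emph{stable Carlsson conjecture}, in which $p$ is large with respect to the space, for certain aspherical manifolds, including nilmanifolds. We compute the stable free rank of every simply connected finite complex.

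\vspace{2mm}\noindent{\bf Theorem 1.} {\sl Let $X$ be a simply connected finite CW complex. Then
$$\rk_p(X)=\rk_{\Q_p}(X)$$
for all but finitely many primes $p$. For each $r$ there is a monic polynomial $f\in\Z[x]$ such that, for $p$ large, $\rk_p(X)\geq r$ if and only if $f$ has a root modulo $p$. The stable free rank of symmetry of $X$ is $\rk_{\mathbb C}(X)$, and it is attained on a set of primes of positive density.}

\vspace{2mm}For $\lambda=2$, the next theorem says that Halperin's conjecture and the stable Carlsson conjecture are equivalent. There is no hypothesis on fundamental groups in (b), (c) or (d).

\vspace{2mm}\noindent{\bf Theorem 2.} {\sl For a real number $\lambda>1$ the following statements are equivalent.
\begin{enumerate}
\item[(a)] $b(M;\Q)\geq\lambda^r$ whenever $T^r$ acts freely and smoothly on a simply connected closed manifold $M$.
\item[(b)] $b(X;\Q)\geq\lambda^r$ whenever $X$ is a nonempty finite $T^r$-CW complex with finite isotropy groups.
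\item[(c)] For all $n$ and $r$ there is $p_0$ with the following property. If $p>p_0$ and $X$ is a nonempty finite dimensional free $(\Z/p)^r$-CW complex with $H^{>n}(X;\F_p)=0$, then $b(X;\F_p)\geq\lambda^r$.
\item[(d)] Every nonempty finite complex $X$ satisfies $b(X;\F_p)\geq\lambda^{\rk_p(X)}$ for all large $p$.
\end{enumerate}}

We do not prove either conjecture. Moreover, unlike Hanke's, our bounds on $p$ are not explicit.

Both theorems rest on the following one, in which we take a limit of the cochain algebras instead of the actions. Here $\cU$ is a nonprincipal ultrafilter on the set of primes, ``for most $p$'' means for all $p$ in some member of $\cU$, and $K_\cU=\ult\F_p$. This is a field of characteristic zero.

\vspace{2mm}\noindent{\bf Theorem 3.} {\sl Fix $n$, $r$ and $b$. For most $p$, let $X_p$ be a nonempty finite dimensional free $(\Z/p)^r$-CW complex such that $b(X_p;\F_p)\leq b$ and $\widetilde H^q(X_p;\F_p)=0$ for $q\leq1$ and for $q>n$. Then there is a toral pair $(A,t)$ of rank $r$ over $K_\cU$ with $A_t\simeq\ult C^*(X_p;\F_p)$.}

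\vspace{2mm}The use of ultraproducts over the primes goes back to Ax and Kochen \cite{AK}, and Barthel, Schlank and Stapleton \cite{BSS} have applied it to stable homotopy theory. The plan of replacing mod $p$ cochains by commutative algebras in order to study free actions is due to Hanke, who uses tame homotopy theory.

\section{Rational homotopy and ultraproducts}

We refer to \cite{FHT} for Sullivan models, and to \cite{BK} and \cite{MP} for $p$-completion.

For a commutative ring $k$, let $\CAlg_k$ be the $\infty$-category of $E_\infty$-algebras over $k$, graded cohomologically. It contains the cochain algebras $C^*(Y;k)$, and its pushouts are relative tensor products. All tensor products are derived. If $k$ contains $\Q$, then $\CAlg_k$ is modelled by the $\Z$-graded commutative differential algebras over $k$ \cite[Proposition 7.1.4.11]{Lu}, and $C^*(Y;\Q)$ corresponds to Sullivan's algebra $A_{PL}(Y)$. In this case the algebras $(\land W,0)$ are the free objects, so a morphism defined on $(\land W,0)$ is determined up to homotopy by the cohomology classes of the images of the generators. For a toral pair we have $A_t\simeq A\otimes_{K[t]}K$, where $K[t]=K[t_1,\ldots,t_r]$.

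\vspace{2mm}\noindent{\bf Lemma 1.} {\sl Let $K$ be a field of characteristic zero. Suppose that $\mathcal B\in\CAlg_K$ has finite dimensional cohomology, with $H^{<0}=0$, $H^0=K$ and $H^1=0$. Then $\mathcal B$ is equivalent to an algebra $A$ satisfying (i).}

\vspace{2mm}\noindent{\it Proof.} Represent $\mathcal B$ by a commutative differential algebra, and let $S$ be a complement of $d\mathcal B^0$ in $\mathcal B^1$. The subalgebra $K\oplus S\oplus\mathcal B^{\geq2}$ has the same cohomology as $\mathcal B$. Its minimal model has finite type and is zero in degree $1$. Choose $N\geq3$ with $H^{>N}(\mathcal B)=0$. In the minimal model, the elements of degree $>N$ and a complement of the cocycles in degree $N$ span an acyclic ideal. Take for $A$ the quotient. \hfill$\square$

\vspace{2mm}If $q$ is the top degree of $H(A)$, the Gysin sequence shows that $q+r$ is the top degree of $H(A_t)$. A toral pair of rank $r$ for an $n$-dimensional complex therefore satisfies
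\begin{equation}\label{top}
r\leq n\qquad\mbox{and}\qquad H^{>n-r}(A)=0.
\end{equation}

\noindent{\bf Lemma 2.} {\sl Let $X$ be a simply connected finite complex and let $r\geq0$. There is a scheme $\mathcal V$ of finite type over $\Q$ such that, for every field $K$ of characteristic zero, $\rk_K(X)\geq r$ if and only if $\mathcal V(K)\neq\emptyset$.}

\vspace{2mm}\noindent{\it Proof.} Let $(A,t)$ be a toral pair for $X$ over $K$, and let $K[t]\otimes\land W\to A$ be a minimal relative Sullivan model. Its fibre $\land W$ is minimal and equivalent to $A_t$, so $W\cong V\otimes K$. Divide $K[t]\otimes\land W$ by an acyclic ideal as in Lemma 1, with $N=\max(3,\dim X)$. We obtain a toral pair for $X$ of the same rank, whose dimension and top degree are bounded in terms of $X$ alone. Hence only finitely many ranks, and finitely many graded vector spaces $A$, have to be considered.

Fix one of them. Take as unknowns the structure constants of $A$, the coordinates of the $t_i$, and the coordinates of the images under $\psi:\land V\otimes K\to A_t$ of a basis of $V$. They are finite in number, since $V$ has finite type and $A_t$ is finite dimensional. The axioms for $A$, the relations $dt_i=0$ and the relation $d\psi=\psi d$ are finitely many polynomial equations over $\Q$. The independence of the $t_i$ and the bijectivity of $H(\psi)$ are conditions on ranks of matrices. The solutions are thus the $K$-points of a finite union of locally closed subsets of an affine space. Let $\mathcal V$ be the disjoint union of all these subsets, for the ranks between $r$ and $\dim X$. \hfill$\square$

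\vspace{2mm}\noindent{\bf Lemma 3.} {\sl For every scheme $\mathcal V$ of finite type over $\Q$ there is a monic $f\in\Z[x]$, constant exactly when $\mathcal V$ is empty, such that
\begin{enumerate}
\item[(1)] for $p$ large, $\mathcal V(\Q_p)\neq\emptyset$ if and only if $f$ has a root modulo $p$;
\item[(2)] for every $\cU$, $\mathcal V(K_\cU)\neq\emptyset$ if and only if $f$ has a root modulo most $p$.
\end{enumerate}}

\noindent{\it Proof.} Partition $\mathcal V$ into finitely many smooth integral affine subschemes $\mathcal V_i$. The algebraic closure $F_i$ of $\Q$ in the function field of $\mathcal V_i$ lies in its coordinate ring, and $\mathcal V_i$ is geometrically integral over $F_i$. Write $F_i=\Q[x]/(f_i)$ with $f_i\in\Z[x]$ monic, and put $f=\prod f_i$.

A point of $\mathcal V_i$ over a field gives a root of $f_i$ in that field. This proves the ``only if'' parts. Conversely, for a suitable $m$, each $\mathcal V_i$ extends to a smooth affine scheme over $\Z[1/m][x]/(f_i)$ with geometrically integral fibres. If $p$ is large and $f_i$ has a root modulo $p$, this scheme has an $\F_p$-point by the Lang--Weil estimate \cite{LW}, and then a $\Z_p$-point by Hensel's lemma. A choice of $\F_p$-points for most $p$ defines a $K_\cU$-point. \hfill$\square$

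\vspace{2mm}The ultraproduct of a sequence $(M_p)$ of spaces, complexes or $E_\infty$-algebras is
$$\ult M_p=\operatorname*{colim}_{I\in\cU}\ \prod_{p\in I}M_p .$$
Its homotopy groups, or its cohomology groups, are the ultraproducts of those of the $M_p$, one degree at a time. Recall that an ultraproduct of group homomorphisms is bijective if and only if most of them are. If each $M_p$ is a module or an algebra over $R_p$, then $\ult M_p$ is one over $\ult R_p$. Ultraproducts commute with finite homotopy limits. In particular they are exact on complexes, and for a finite complex $X$ and rings $k_p$ we have
\begin{equation}\label{fin}
\ult\Map(X,Y_p)\simeq\Map(X,\ult Y_p),\qquad \ult C^*(X;k_p)\simeq C^*(X;\ult k_p).
\end{equation}

Put $\cO=\ult\Z_p$. This is a henselian local ring containing $\Q$, with residue field $K_\cU$. By Hensel's lemma a maximal subfield of $\cO$ maps isomorphically onto $K_\cU$ (see \cite{AK}). We fix such a subfield and identify it with $K_\cU$. For a sequence of spaces $Y=(Y_p)$ we write
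$$C(Y)=\ult C^*(Y_p;\Z_p)\in\CAlg_\cO .$$
We call $Y$ a \emph{tower} if it is obtained from the constant sequence of points by finitely many steps of the form
\begin{equation}\label{step}
Y_p=\mbox{the homotopy fibre of a map }\kappa_p:Y'_p\to K(\Z_p^m,j+1),
\end{equation}
where $m$ and $j\geq1$ do not depend on $p$. The maps $\kappa_p$ define $m$ classes in $H^{j+1}(C(Y'))$, and any $m$ classes arise in this way.

\vspace{2mm}\noindent{\bf Lemma 4.} {\sl
\begin{enumerate}
\item[(1)] In a step {\rm(\ref{step})} of a tower, $C(Y)$ is obtained from $C(Y')$ by freely adjoining $m$ generators of degree $j$ whose differentials represent these classes.
\item[(2)] If $Y$ is a tower and $X$ is a finite complex, every morphism $C(Y)\to C^*(X;\cO)$ in $\CAlg_\cO$ is induced, up to homotopy, by a sequence of maps $X\to Y_p$.
\end{enumerate}}

\noindent{\it Proof.} (1) Let $E_p=K(\Z_p^m,j+1)$ and $R=C^*(K(\Z^m,j+1);\Z)$. We have $C^*(E_p;\Z_p)\simeq R\otimes\Z_p$. Since each group $H^q(R)$ is finitely generated, $C(E)\simeq R\otimes\cO$. As $\cO$ contains $\Q$, this is the free $\cO$-algebra on $m$ generators of degree $j+1$.

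The augmentation ideal $\overline R$ is equivalent to a complex of finitely generated free abelian groups in degrees $\geq j+1$. Let $L$ be an $R$-module with $H^{<0}(L)=0$. The bar construction filters $L\otimes_R\Z$ with quotients $L\otimes(\overline R[1])^{\otimes i}$, and the $i$-th quotient has no cohomology in degrees $<i$. In any bounded range of degrees, therefore, only finitely many shifted copies of $L$ are involved. It follows that
$$(\ult L_p)\otimes_R\Z\simeq\ult(L_p\otimes_R\Z)$$
for every sequence of such modules.

Take $L_p=C^*(Y'_p;\Z_p)$. The spaces of a tower have mod $p$ cohomology of finite type. Hence the map $L_p\otimes_R\Z\to C^*(Y_p;\Z_p)$ is an equivalence modulo $p$, by the Eilenberg--Moore theorem. The cohomology of both sides is finitely generated over $\Z_p$ in each degree, so the map is an equivalence. We obtain
\begin{equation}\label{push}
C(Y)\simeq C(Y')\otimes_{C(E)}\cO,
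\end{equation}
which is assertion (1).

(2) Restriction of cochains to a point defines a map, natural in $Y$,
$$e_Y:\ult Y_p\longrightarrow\Map_{\CAlg_\cO}(C(Y),\cO).$$
For $Y=E$ both sides are spaces $K(\cO^m,j+1)$, and on $\pi_{j+1}$ the map evaluates the fundamental classes on spheres. So $e_E$ is an equivalence. The source of $e$ takes the fibre sequence (\ref{step}) to a fibre sequence, and so does the target, by (\ref{push}). By induction, $e_Y$ is an equivalence for every tower. Now apply $\Map(X,-)$ and use (\ref{fin}). \hfill$\square$

\section{Proof of Theorem 1}

Fix $\cU$, and write $K=K_\cU$ and $n=\dim X$. We will prove that, for every $r$,
\begin{equation}\label{main}
\rk_p(X)\geq r\mbox{ for most }p\quad\Longleftrightarrow\quad\rk_K(X)\geq r .
\end{equation}

This implies the theorem. Indeed (\ref{main}) gives $\rk_p(X)=\rk_K(X)$ for most $p$, and Lemmas 2 and 3 give $\rk_{\Q_p}(X)=\rk_K(X)$ for most $p$. The set of primes with $\rk_p(X)\neq\rk_{\Q_p}(X)$ thus belongs to no nonprincipal ultrafilter, so it is finite. The polynomial $f$ is the one provided by Lemmas 2 and 3. It is nonconstant exactly when $\rk_{\mathbb C}(X)\geq r$, and it then has a root modulo a set of primes of positive density, by Chebotarev's theorem.

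Suppose that the left hand side of (\ref{main}) holds. Theorem 3 applies to a sequence of free $(\Z/p)^r$-complexes $X_p\simeq X$. Together with (\ref{fin}), it gives a toral pair of rank $r$ with $A_t\simeq C^*(X;K)\simeq\land V\otimes K$. Since $\land V\otimes K$ is a Sullivan algebra, this is a toral pair for $X$.

Conversely, let $(A,t)$ be a toral pair for $X$ over $K$, of some rank $r\geq1$. We have to construct a free action of $G=(\Z/p)^r$ for most $p$.

\vspace{2mm}\noindent{\it Step 1: a tower realizing $A$ in low degrees.} Let $\land W\to A$ be the minimal model of $A$. The space $W=W^{\geq2}$ has finite type. Put $N=n+2$. By Lemma 4(1), applied successively with $j=2,\ldots,N$, there is a tower $Y$ of simply connected $p$-complete spaces with
$$C(Y)\simeq\land W^{\leq N}\otimes_K\cO .$$
By Lemma 4(2), the extension of scalars to $\cO$ of the morphism
$$\land W^{\leq N}\to A\to A_t\simeq C^*(X;K)$$
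is induced by maps $g_p:X\to Y_p$.

The classes $t_i\in H^2(A)=H^2(\land W^{\leq N})$ are represented by maps $\tau_p:Y_p\to K(\Z_p^r,2)$. Let $\widetilde Y_p$ be the homotopy fibre of $\tau_p$. As the $t_i$ are exact in $A_t$, the map $g_p$ lifts for most $p$ to a map $\widetilde g_p:X\to\widetilde Y_p$. By Lemma 4(1), the lifts induce a morphism
$$\widetilde g^*:(\land W^{\leq N}\otimes\land(x_1,\ldots,x_r),\ dx_i=t_i)\otimes_K\cO\longrightarrow C^*(X;\cO)$$
which extends $g^*$. Two such extensions differ by an element of $H^1(X;\cO)^r=0$. Hence $\widetilde g^*$ is homotopic to the extension that factors through $A_t\otimes_K\cO$, and it is an isomorphism on cohomology in degrees $\leq N$. Also, by (\ref{top}), $H^q(C(Y))=0$ for $n-r<q\leq N$. Passing from $\Z_p$ to $\F_p$ coefficients, we find that for most $p$
\begin{equation}\label{range}
\begin{array}{l}
H_q(\widetilde g_p;\F_p)\mbox{ is an isomorphism for }q\leq n+1,\\[1mm]
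H_q(Y_p;\F_p)=0\mbox{ for }n-r<q\leq n+1.
\end{array}
\end{equation}
From now on $p$ is a fixed prime with these properties.

\vspace{2mm}\noindent{\it Step 2: removing the homology in high degrees.} The relative homotopy groups of a map between simply connected $p$-complete spaces are Ext-$p$-complete, and so vanish if they vanish modulo $p$. By the Hurewicz theorem, such a map is therefore $k$-connected if its relative mod $p$ homology is zero in degrees $\leq k$. In that case every relative mod $p$ class of degree $k+1$ comes from a relative homotopy class.

We construct simply connected $p$-complete spaces $B^k$, with $H_{>k}(B^k;\F_p)=0$, and maps $B^k\to Y_p$ which are isomorphisms on $H_{\leq k}(-;\F_p)$. Let $B^1$ be a point. Given $B^{k-1}$, attach to it $k$-cells representing a basis of $H_k(Y_p,B^{k-1};\F_p)$, and let $B^k$ be the $p$-completion of the result. The five lemma shows that $B^k$ has the required properties.

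Put $B=B^{n-r}$, and let $\widetilde B$ be the homotopy fibre of $B\to Y_p\to K(\Z_p^r,2)$. By (\ref{range}), the map $B\to Y_p$ is $(n+1)$-connected, and hence so is $\widetilde B\to\widetilde Y_p$. Thus $\widetilde g_p$ lifts to a map $h:X\to\widetilde B$, which is an isomorphism on $H_{\leq n}(-;\F_p)$.

The space $\widetilde B$ fibres over $B$ with fibre $K(\Z_p^r,1)$, and this fibre has the mod $p$ homology of $T^r$. So $H_{>n}(\widetilde B;\F_p)=0$, and $h$ is a mod $p$ homology equivalence. Since $\widetilde B$ is nilpotent and $p$-complete, it is the $p$-completion $X_p^\wedge$. We have obtained a fibration
$$X_p^\wedge\longrightarrow B\longrightarrow K(\Z_p^r,2).$$

\noindent{\it Step 3: a fibration over $BG$ with fibre $X$.} The extension $0\to\Z_p^r\stackrel{p}{\to}\Z_p^r\to G\to0$ defines a map $BG\to K(\Z_p^r,2)$ with homotopy fibre $K(\Z_p^r,1)$. Let $P\to BG$ be the pullback of the above fibration along this map. Then $P$ fibres over $B$ with fibre $K(\Z_p^r,1)$, so $H_{>n}(P;\F_p)=0$.

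As $K(\Z_p^r,2)$ is simply connected, $P\to BG$ is classified by a map $BG\to B\aut_1(X_p^\wedge)$, where $\aut_1$ denotes the monoid of self-maps homotopic to the identity. For a finite source and a nilpotent target, $p$-completion commutes with taking a component of the mapping space (\cite{BK}, \cite{MP}). Hence the map
$$B\aut_1(X)\longrightarrow B\aut_1(X_p^\wedge)$$
is given on homotopy groups by $\pi\to\pi\otimes\Z_p$, with $\pi$ finitely generated. Its relative homotopy groups are therefore uniquely $p$-divisible, and the reduced cohomology of $BG$ with such coefficients is zero. By obstruction theory, the classifying map lifts to $B\aut_1(X)$. We get a fibration $X\to Q\to BG$ whose fibrewise $p$-completion is $P$. In particular $H_{>n}(Q;\F_p)=0$.

\vspace{2mm}\noindent{\it Step 4: finite dimension.} The space $Q$ has fundamental group $G$ and universal cover $\widetilde Q\simeq X$. We may take $Q$ to be a CW complex with finite skeleta \cite{Wa}. Let $C_*$ be the cellular chain complex of $\widetilde Q$, and let $L$ be the cokernel of $C_{N+1}\to C_N$, where still $N=n+2$. The module $L$ embeds in $C_{N-1}$, so it is free over $\Z$, and $C_{\geq N}$ is a free resolution of it over $\Z G$. Therefore
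$$\operatorname{Tor}_1^{\F_pG}(L/pL,\F_p)=H_{N+1}(Q;\F_p)=0,$$
and $L/pL$ is free over the local ring $\F_pG$.

For a $p$-group $G$, a $\Z$-free $\Z G$-module whose reduction modulo $p$ is free is projective \cite[\S VI.8]{Br}. It follows that $H^{N+1}(Q;-)$ vanishes for all local coefficients. We also have $H_{>N}(\widetilde Q)=0$ and $N\geq3$. By Wall's theorem \cite[Theorem E]{Wa}, these conditions imply that $Q$ is homotopy equivalent to a CW complex of dimension at most $N$. The universal cover of that complex is a finite dimensional free $G$-CW complex homotopy equivalent to $X$. This proves (\ref{main}), and hence Theorem 1.

\section{Proof of Theorem 2}

Statement (b) contains (a).

Assume (c), and let $X$ be as in (b). For large $p$, the subgroup $(\Z/p)^r$ of $T^r$ acts freely, $X$ has the equivariant homotopy type of a finite free $(\Z/p)^r$-CW complex, and $b(X;\F_p)=b(X;\Q)$. So (c) implies (b). The same argument shows that (d) implies (a).

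To deduce (d) from (c), choose $r_0$ such that $\lambda^{r_0}$ exceeds the number of cells of $X$, and apply (c) with $n=\dim X$ and each $r\leq r_0$. For large $p$ we obtain first $\rk_p(X)<r_0$, and then the required inequality.

It remains to prove that (a) implies (c). Suppose that (c) fails for some $n$ and $r$. There are then an integer $b$ with $1\leq b<\lambda^r$ and, for infinitely many $p$, a complex $X_p$ as in (c) with $b(X_p;\F_p)\leq b$. Let $\cU$ be a nonprincipal ultrafilter containing this set of primes. Choose $m\geq2$ so large that
\begin{equation}\label{slack}
2c<\lambda^{s},\qquad\mbox{where }c=12m^2b^{m+6}\mbox{ and }s=rm .
\end{equation}

\noindent{\it Step 1: killing the cohomology in low degrees.} In this step the coefficients are $\F_p$. Let $J=X_p*X_p*X_p$ be the triple join, with the diagonal action. It is a free complex containing $X_p$ as its first factor. Since $\widetilde H^*(J)$ is $\widetilde H^*(X_p)^{\otimes3}$ shifted up by two degrees, we have
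$$\widetilde H^{\leq1}(J)=0,\qquad H^0(J,X_p)=0,\qquad\dim H^*(J,X_p)\leq1+(b-1)^3+b\leq2b^3 .$$
Let $Y^k\subset J^m$ consist of the points with at most $k$ coordinates outside $X_p$. It is a finite dimensional free $(\Z/p)^s$-CW complex. The space $H^*(Y^k,Y^{k-1})$ is a sum of $\binom mk$ copies of
$$H^*(J,X_p)^{\otimes k}\otimes H^*(X_p)^{\otimes(m-k)},$$
and so vanishes in degrees $<k$. It follows that $H^{\leq2}(J^m,Y^2)=0$, and hence that $\widetilde H^{\leq1}(Y^2)=0$. It also follows that $H^*(Y^2)$ vanishes above degree $m(3n+2)$, and that
$$b(Y^2;\F_p)\leq\sum_{k=0}^2\binom mk(2b^3)^kb^{m-k}\leq c .$$
Applying Theorem 3 to the complexes $Y^2$, we get a toral pair $(A,t)$ of rank $s$ over $K_\cU$ with $\dim H(A_t)\leq c$.

\vspace{2mm}\noindent{\it Step 2: descent to $\Q$.} Choose a homogeneous basis of $A$, a nonzero minor of maximal size of the differential of $A_t$, and a nonzero $s\times s$ minor of the coordinates of the $t_i$. The structure constants of $(A,t)$ and the inverses of these two minors generate a $\Q$-algebra of finite type. Its quotient by a maximal ideal is a number field $F$. Specializing, we may assume that $(A,t)$ is a toral pair over $F$.

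Let $\delta=[F:\Q]$, and let $E$ be a Galois closure of $F$, with Galois group $\Gamma$ over $\Q$. Each of the $\delta$ embeddings $\sigma:F\to E$ gives a toral pair $(A^\sigma,t^\sigma)$ over $E$. The group $\Gamma$ acts on the tensor product $\bigotimes_\sigma A^\sigma$, formed over $E$, by semilinear automorphisms of differential algebras which permute the factors. It preserves the $E$-span of the $s\delta$ elements $t_i^\sigma$.

Let $A'$ be the algebra of invariants, and let $t'$ be a $\Q$-basis of the invariants of that span. By Galois descent, $(A',t')$ is a toral pair of rank $s\delta$ over $\Q$, and
$$A'_{t'}\otimes E\cong\bigotimes_\sigma A^\sigma_{t^\sigma}.$$
Hence $\dim H(A'_{t'})\leq c^\delta$.

\vspace{2mm}\noindent{\it Step 3: a manifold.} The algebra $A'$ is a model of a simply connected finite simplicial complex $B$ \cite[\S\S9, 17]{FHT}. The classes $t'$ map $\pi_2(B)=H_2(B;\Z)$ onto a lattice in $\Q^{s\delta}$. After a change of the basis $t'$, this lattice is $\Z^{s\delta}$, and the classes $t'$ are integral.

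Let $D$ be a compact smooth regular neighbourhood of $B$ in a Euclidean space of large dimension, so that $\partial D\to D$ is $3$-connected. Let $Z\to D$ be the smooth principal $T^{s\delta}$-bundle with Chern classes $t'$. Then $Z$ and $M=\partial Z$ are simply connected, and $A'_{t'}$ is a model of $Z$. The torus $T^{s\delta}$ acts freely on the closed manifold $M$. By Lefschetz duality and (\ref{slack}),
$$b(M;\Q)\leq2\,b(Z;\Q)\leq2c^\delta\leq(2c)^\delta<\lambda^{s\delta}.$$
This contradicts (a), and Theorem 2 is proved.

\section{Proof of Theorem 3}

We may restrict to odd primes. Write $K=K_\cU$, $G_p=(\Z/p)^r$ and $B_p=X_p/G_p$, and consider the following objects of $\CAlg_K$:
$$\mathcal R=\ult C^*(BG_p;\F_p),\qquad\mathcal A=\ult C^*(B_p;\F_p),\qquad\mathcal C=\ult C^*(X_p;\F_p).$$
The fibrations $X_p\to B_p\to BG_p$ give a commutative square
\begin{equation}\label{square}
\begin{array}{ccc}
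\mathcal R&\longrightarrow&\mathcal A\\
\downarrow&&\downarrow\\
K&\longrightarrow&\mathcal C .
\end{array}
\end{equation}
We have $H(\mathcal R)=\land(a_1,\ldots,a_r)\otimes K[t_1,\ldots,t_r]$, with $|a_i|=1$ and $|t_i|=2$. Since $K$ has characteristic zero, $\mathcal R$ is the free object of $\CAlg_K$ on these classes.

We first check that
\begin{equation}\label{bounded}
H^{>n}(\mathcal A)=0 .
\end{equation}
As $B_p$ is finite dimensional, there is a largest $q$ with $H^q(B_p;\F_p)\neq0$. The composition factors of a finite $\F_pG_p$-module $L$ are all trivial, so $H^{q+1}(B_p;L)=0$. Taking for $L$ the augmentation ideal, we see that
$$H^q(X_p;\F_p)=H^q(B_p;\F_pG_p)\longrightarrow H^q(B_p;\F_p)$$
is surjective. Therefore $q\leq n$, which gives (\ref{bounded}).

Next we show that (\ref{square}) is a pushout. Regard $C^*(X_p;\F_p)$ as an object of the derived category of $\F_pG_p$, and refine its Postnikov filtration by composition series of the cohomology modules. This gives a filtration
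$$0=M_{p,0}\to M_{p,1}\to\cdots\to M_{p,\ell}=C^*(X_p;\F_p),\qquad\ell\leq b,$$
whose $j$-th cofibre is the trivial module $\F_p$ placed in some degree $d_j$. We have $d_1=0$, and $2\leq d_j\leq n$ for $j>1$. There are finitely many possible lists $(d_1,\ldots,d_\ell)$, so the list is the same for most $p$.

Taking homotopy fixed points is an exact functor to modules over $C^*(BG_p;\F_p)$. It sends $C^*(X_p;\F_p)$ to $C^*(B_p;\F_p)$, and the natural map $M^{hG_p}\to M$ is linear over the augmentation $C^*(BG_p;\F_p)\to\F_p$. The $\mathcal R$-modules $\mathcal A_j=\ult M_{p,j}^{hG_p}$ thus form a finite filtration of $\mathcal A$ with cofibres $\mathcal R[-d_j]$, and we have compatible maps
$$\mathcal A_j\otimes_{\mathcal R}K\longrightarrow\ult M_{p,j}.$$
On the $j$-th cofibres these maps induce the canonical equivalence $\mathcal R[-d_j]\otimes_{\mathcal R}K\simeq K[-d_j]$. By induction on $j$,
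\begin{equation}\label{fibre}
\mathcal A\otimes_{\mathcal R}K\simeq\mathcal C .
\end{equation}

We now discard the classes of degree one. Since $\mathcal R$ is free, there is a morphism $\mathcal R\to K[t]$ with $a_i\mapsto0$ and $t_i\mapsto t_i$. Its composite with $K[t]\to K$ is homotopic to the augmentation of $\mathcal R$. Put
$$\mathcal B=\mathcal A\otimes_{\mathcal R}K[t].$$
By (\ref{fibre}), $\mathcal B\otimes_{K[t]}K\simeq\mathcal C$.

The filtration of $\mathcal A$ induces a finite filtration of $\mathcal B$ with cofibres $K[t][-d_j]$. Consequently $H(\mathcal B)$ is a finitely generated $K[t]$-module, and
$$H^{<0}(\mathcal B)=0,\qquad H^0(\mathcal B)=K,\qquad H^1(\mathcal B)=0 .$$
By (\ref{bounded}) we have $t_i^{n+1}=0$ in the ring $H(\mathcal A)$, and hence also in $H(\mathcal B)$. So $H(\mathcal B)$ is finite dimensional.

By Lemma 1, $\mathcal B$ is equivalent to an algebra $A$ satisfying (i). Represent the classes $t_i$ by cocycles in $A^2$. Then
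$$A_t\simeq\mathcal B\otimes_{K[t]}K\simeq\mathcal C .$$
Finally, a linear relation among the $t_i$ would give a nonzero class in $H^1(A_t)=H^1(\mathcal C)=0$. Thus $(A,t)$ is a toral pair of rank $r$, and Theorem 3 follows.

\begin{thebibliography}{99}

\bibitem{AK} J. Ax and S. Kochen, Diophantine problems over local fields I, \emph{Amer. J. Math.} 87 (1965), 605--630.

\bibitem{BSS} T. Barthel, T. Schlank and N. Stapleton, Chromatic homotopy theory is asymptotically algebraic, \emph{Invent. Math.} 220 (2020), 737--845.

\bibitem{BK} A. K. Bousfield and D. M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. 304, Springer, 1972.

\bibitem{Br} K. S. Brown, \emph{Cohomology of groups}, Graduate Texts in Math. 87, Springer, 1982.

\bibitem{Ca} G. Carlsson, Free $(\Z/2)^k$-actions and a problem in commutative algebra, in \emph{Transformation groups, Pozna\'n 1985}, Lecture Notes in Math. 1217, Springer, 1986, 79--83.

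\bibitem{DS} J. Daura Serrano, Large and iterated finite group actions on manifolds admitting non-zero degree maps to nilmanifolds, arXiv:2506.11174.

\bibitem{FHT} Y. F\'elix, S. Halperin and J.-C. Thomas, \emph{Rational homotopy theory}, Graduate Texts in Math. 205, Springer, 2001.

\bibitem{Hal} S. Halperin, Rational homotopy and torus actions, in \emph{Aspects of topology}, London Math. Soc. Lecture Note Ser. 93, Cambridge Univ. Press, 1985, 293--306.

\bibitem{Han} B. Hanke, The stable free rank of symmetry of products of spheres, \emph{Invent. Math.} 178 (2009), 265--298.

\bibitem{IW} S. B. Iyengar and M. E. Walker, Examples of finite free complexes of small rank and small homology, \emph{Acta Math.} 221 (2018), 143--158.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem{Lu} J. Lurie, \emph{Higher algebra}, 2017.

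\bibitem{MP} J. P. May and K. Ponto, \emph{More concise algebraic topology}, Univ. of Chicago Press, 2012.

\bibitem{Mu} I. Mundet i Riera, Actions of large finite groups on manifolds, arXiv:2303.07784.

\bibitem{Va} K. VandeBogert, Carlsson's conjecture and the generalized total rank conjecture in characteristic two, arXiv:2607.22844.

\bibitem{Wa} C. T. C. Wall, Finiteness conditions for CW-complexes, \emph{Ann. of Math.} 81 (1965), 56--69.

\end{thebibliography}

\end{document}
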